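\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ddc}{\mathrm{dd}^{\rm c}}
\newcommand{\dc}{\mathrm{d}^{\rm c}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}

\begin{document}

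\title{Uniqueness of singular cscK metrics on log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact K\"ahler log canonical pair $(X,\Delta)$, any two finite energy minimizers of the Mabuchi functional in a K\"ahler class differ by an element of $\Aut_0(X,\Delta)$, and each of them is a cscK metric on $X_{\rm reg}\setminus\Delta$. No coercivity is assumed, and none can be deduced: we give a log canonical sixfold with a minimizing cscK metric whose Mabuchi functional is not proper modulo automorphisms.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A basic question, going back to Calabi, is whether a K\"ahler class determines its constant scalar curvature K\"ahler (cscK) metric up to automorphisms. On compact K\"ahler manifolds the answer is yes. This is due to Bando--Mabuchi \cite{BM87} for Fano K\"ahler--Einstein metrics and, after \cite{Che00,Don01,CT08}, to Berman--Berndtsson \cite{BB17} in general. Two more theorems belong to the same picture. Finite energy minimizers of the Mabuchi functional are smooth \cite{BDL20,CC21b}, and the existence of a cscK metric makes this functional proper modulo automorphisms \cite{BDL20}, as Tian conjectured \cite{Tia00}.

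Moduli theory asks for these results on singular varieties, and klt singularities are not enough. The singularities allowed by K-semistability are the semi-log canonical ones \cite{Oda13}, and they do occur on stable varieties. Normalizing such a variety gives a log canonical (lc) pair.

For K\"ahler--Einstein metrics, uniqueness is known on log Fano pairs \cite{Ber15,BBEGZ19} and on canonically polarized lc pairs \cite{BG14}. For cscK metrics it has been studied under prescribed asymptotics along a divisor in a manifold, of cone type \cite{Zhe19} or of Poincar\'e type \cite{Auv17,XZ25}. On manifolds, Xiao \cite{Xia26} proved convexity of the Mabuchi functional for normal crossing boundaries with cusps. On klt varieties with coercive Mabuchi functional, minimizing cscK metrics were constructed by Pan--T\^o--Trusiani \cite{PTT23} in the smoothable case, by Pan--T\^o \cite{PT26} given a resolution of Fano type \cite{BJT26}, and by Liu \cite{Liu26} for all polarized klt varieties. These three papers concern existence, and they use the klt condition throughout.

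\medskip

This article decides which of the three theorems above survive on lc pairs. Uniqueness and regularity do, and properness does not.

Let $X$ be a connected normal compact K\"ahler space of dimension $n\ge2$ with a K\"ahler form $\omega$. Let $\Delta$ be an effective $\mathbb Q$-divisor such that $K_X+\Delta$ is $\mathbb Q$-Cartier and $(X,\Delta)$ is lc. Put $X^\circ=X_{\rm reg}\setminus\operatorname{Supp}\Delta$. The Mabuchi functional $M$ on the finite energy space $\cE^1$ is defined in \eqref{eq:M}. A \emph{minimizer} always means a minimizer of $M$ on $\cE^1$.

Our main result is the following.

\begin{theorem}\label{thm:main}
If $u_0$ and $u_1$ are minimizers, then $\omega_{u_1}=\varphi^*\omega_{u_0}$, where $\varphi\in\Aut_0(X,\Delta)$ is the time-one flow of a real holomorphic vector field on $X$ tangent to $\Delta$.
\end{theorem}

It depends on a regularity theorem.

\begin{theorem}\label{thm:reg}
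Every minimizer defines a singular cscK metric in the sense of Definition~\ref{def:cscK}. In particular it is a smooth cscK metric on $X^\circ$.
\end{theorem}

Write $J(u)=\sup u-E(u)$, where $E$ is the Monge--Amp\`ere energy. This is Aubin's functional up to a bounded term. Let $J_G(u)$ be the infimum of $J$ over the potentials of the $G$-orbit of $\omega_u$.

\begin{theorem}\label{thm:ex}
There is a polarized lc sixfold $(X,L)$, with $\Delta=0$ and $G=\Aut_0(X)=\mathbb C^*$, such that $M$ has a minimizer in $c_1(L)$, and yet $M(u_k)\to\inf M$ and $J_G(u_k)\to\infty$ for some sequence $u_k\in\cE^1$.
\end{theorem}

Theorem~\ref{thm:main} is a statement about minimizers. We show that a solution of the cscK equation on $X^\circ$ minimizes $M$ only under a curvature bound (Proposition~\ref{prop:crit}), and we do not treat this converse to Theorem~\ref{thm:reg} in general.

\medskip

The proof of Theorem~\ref{thm:reg} is built on Liu's idea \cite{Liu26}. One perturbs the equation on a resolution, where the perturbed functional need not be coercive. A variational property of the limits shows that solutions avoid a window of entropy values, and Schauder's fixed point theorem, applied to a map cut off in that window, produces solutions. We combine this with the penalization method of Berman--Darvas--Lu \cite{BDL20}.

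On an lc pair the adapted measure has infinite mass, and this requires three new steps. First, we damp the measure and prove estimates with arbitrarily small logarithmic poles, uniformly in the damping (Theorem~\ref{thm:C0}). Second, the damping destroys convexity, but the loss is matched by the change in entropy (Proposition~\ref{prop:compare}). Third, the difference of two minimizers may be unbounded, so spatial cutoffs alone do not justify integration by parts along the geodesic joining them. We also cut off in the velocity of the geodesic, which is constant along the leaves of the Monge--Amp\`ere foliation. The aim of that computation, a holomorphic vector field, is the same as in \cite{CT08,Ber15}.

\medskip

Section~\ref{sec:pre} sets up the potential theory. Section~\ref{sec:est} introduces the perturbed equations and estimates their solutions. Section~\ref{sec:proof} proves Theorems~\ref{thm:reg} and~\ref{thm:main}, and Section~\ref{sec:ex} proves Theorem~\ref{thm:ex}.

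\medskip
\noindent\textbf{Use of AI.} This paper was written by an AI model.

\section{Preliminaries}\label{sec:pre}

\subsection{Potential theory on a log resolution}

We use $\ddc=\frac{i}{2\pi}\partial\bar\partial$. Fix a log resolution $\pi:Y\to X$ which is a composition of blow-ups and an isomorphism over $X^\circ$. Let $D=\sum D_i$ be the complement of $X^\circ$ in $Y$. We assume $D\neq\emptyset$, the other case being classical. Write
\[
K_Y+\sum b_iD_i=\pi^*(K_X+\Delta).
\]
Then $b_i\le1$ for all $i$, and $b_i>0$ unless $D_i$ is exceptional. Pullbacks by $\pi$ are suppressed.

Let $s_i$ define $D_i$. Since $\pi$ is projective, there are $d_i\in(0,1]$ and Hermitian metrics on $\mathcal O(D_i)$, with curvatures $\Theta_i$ and with $|s_i|\le1$, such that
\[
\omega_Y:=\omega-\sum d_i\Theta_i\ \text{ is K\"ahler},\qquad \rho:=\sum d_i\log|s_i|^2\le-1 .
\]
Thus $\omega+\ddc\rho=\omega_Y+\sum d_i[D_i]$.

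For $\eps\in[0,1]$ put $\omega_\eps=\omega+\eps\omega_Y$ and $V_\eps=\int\omega_\eps^n$. For $u\in\PSH(\omega_\eps)$ write $\omega_u=\omega_\eps+\ddc u$ and $\MA(u)=V_\eps^{-1}\omega_u^n$, and let $\tr_u$ and $\Delta_u=\tr_u\ddc$ be the trace and Laplacian of $\omega_u$. For a smooth closed real $(1,1)$-form $\alpha$ set
\begin{gather*}
E(u)=\frac1{(n+1)V_\eps}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega_\eps^{n-j},\qquad
E_\alpha(u)=\frac1{V_\eps}\sum_{j=0}^{n-1}\int u\,\alpha\wedge\omega_u^j\wedge\omega_\eps^{n-1-j},\\
\bar\alpha=nV_\eps^{-1}\int\alpha\wedge\omega_\eps^{n-1},\qquad J_\alpha=E_\alpha-\bar\alpha E .
\end{gather*}
The value of $\eps$ will be clear from the potential. The space $\cE^1$ consists of the $u\in\PSH(\omega)$ with $E(u)>-\infty$. Put $I(u,v)=\int(u-v)(\MA(v)-\MA(u))$, and $E^*(m)=\sup_{u\in\cE^1}(E(u)-\int u\,m)$ for a probability measure $m$.

We use the following facts from \cite{BEGZ10,BBGZ13,BBEGZ19,DNG18,DDL18}, and from \cite[Section 1]{PTT23} for $E_\alpha$.

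\begin{enumerate}
\item[(F1)] $E(v)-E(u)\le\int(v-u)\MA(u)$. If $\sup u=0$, then $J(u)\le\int(-u)\MA(u)\le(n+1)J(u)$.
\item[(F2)] Mixed Monge--Amp\`ere measures of potentials in $\cE^1$ have full mass and do not charge $D$. The integrals $\int u_0\,\omega_{u_1}\wedge\dots\wedge\omega_{u_n}$ are finite and strongly continuous, and they can be integrated by parts. If $\alpha$ is smooth on $X$, then $E_\alpha$ is strongly continuous and $|J_\alpha|\le C_\alpha J$.
\item[(F3)] For potentials with $\sup=0$, strong convergence $u_j\to u$ is equivalent to $I(u_j,u)\to0$. It is also equivalent to weak convergence of $\MA(u_j)$ to $\MA(u)$ together with convergence of $E^*$. The functional $E^*$ is weakly lower semicontinuous, and $I$ satisfies a quasi-triangle inequality.
\item[(F4)] $E^*(\MA(u))=J_\omega(u)\ge J(u)/(n+1)-C$. If $v$ is a smooth K\"ahler potential on $X$, then
\[
\tfrac1{n+1}I(u,v)\le J_{\omega_v}(u)-J_{\omega_v}(v)\le I(u,v).
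\]
\item[(F5)] Let $u_0,u_1$ be bounded. The geodesic $u_s$ is the largest $\omega_\eps$-psh function $U(z,x)=u_s(x)$, $s=\log|z|^2\in(0,1)$, with boundary values at most $u_0,u_1$. It satisfies $\Omega^{n+1}=0$, where $\Omega=\omega_\eps+\ddc U$, and $|\dot u_s|\le\|u_1-u_0\|_\infty$. The second derivative of $s\mapsto E_\alpha(u_s)$ is the measure
\[
\nu_\alpha=V_\eps^{-1}s_*(\alpha\wedge\Omega^n).
\]
Geodesics in $\cE^1$ are decreasing limits of bounded ones. They are strongly continuous in $s$ and in the endpoints, and $E$ is affine along them.
\end{enumerate}

We also need three analytic results.

\begin{enumerate}
\item[(F6)] For $\eps>0$ and a smooth volume form $\nu$ of mass one, $\MA(\psi)=\nu$ has a smooth solution with $\sup\psi=0$ \cite{Yau78}. For $p>1$, an $L^p$ bound on the density of $\nu$ bounds $\|\psi\|_\infty$ independently of $\eps$ \cite{Kol98,DP10}.
\item[(F7)] There is $\lambda_0>0$ such that $\int e^{-\lambda_0\psi}\omega_Y^n\le C$ for all $\psi\in\PSH(\omega+\omega_Y)$ with $\sup\psi=0$ \cite{Tia00}.
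\item[(F8)] Every $\omega$-psh function on $X$ is a decreasing limit of continuous ones \cite{CC25}. By Richberg's theorem \cite{Ric68}, smooth K\"ahler potentials on $X$ are therefore strongly dense in $\cE^1$.
\end{enumerate}

As in \cite{BG14}, a weight of finite energy compensates for the infinite mass of the adapted measure. Put $\chi=-(-\rho)^{1/(n+2)}$. This function is $\omega$-psh, and $\int e^\chi\prod|s_i|^{-2}\omega_Y^n<\infty$.

\begin{lemma}\label{lem:chi}
Uniformly in $\eps\in[0,1]$, we have $E(\chi)\ge-C$ and $\int(-\chi)\MA(u)\le C(1+J(u))$ for all $u\in\PSH(\omega_\eps)$ of finite energy.
\end{lemma}

\begin{proof}
The capacity of $\{\rho<-t\}$ is $O(1/t)$, so that of $\{\chi<-t\}$ is $O(t^{-n-2})$. Hence $\int^\infty t^n\,\mathrm{Cap}\{\chi<-t\}\,dt<\infty$, which gives finite energy for $\eps=1$ \cite[Section 2]{BBGZ13}. Since $\chi\le0$, the quantity $V_\eps E(\chi)$ decreases with $\eps$. This proves the first bound. The second follows from (F1) with $v=\chi$.
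\end{proof}

\begin{lemma}\label{lem:conv}
Let $\eps_k\to0$. Suppose that $v_k\in\PSH(\omega_{\eps_k})$ are uniformly bounded and converge locally uniformly on $X^\circ$ to $v\in\PSH(\omega)$. Then $\MA(v_k)\to\MA(v)$ weakly and $\int\chi\,\MA(v_k)\to\int\chi\,\MA(v)$. If $\alpha_k\to\alpha$ are smooth closed forms, then $J_{\alpha_k}(v_k)\to J_\alpha(v)$.
\end{lemma}

\begin{proof}
On $X^\circ$ use the Bedford--Taylor continuity theorem. The Chern--Levine--Nirenberg inequality gives $\int(-\rho)\,\omega_Y^j\wedge\omega_{v_k}^{n-j}\le C$. Since $\chi=o(\rho)$ near $D$, small neighborhoods of $D$ contribute uniformly little.
\end{proof}

\subsection{The Mabuchi functional and singular cscK metrics}

A smooth Hermitian metric on $K_X+\Delta$ defines an adapted measure
\[
\mu=\prod|s_i|^{-2b_i}\,dV,
\]
where $dV$ is a smooth volume form on $Y$. On $X^\circ$ we have $\Ric(\mu)=\theta$, where $\theta$ is a smooth form on $X$ representing $-c_1(K_X+\Delta)$. Fix $K_0$ with $\pm\theta\le K_0\omega$.

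Let $u\in\cE^1$ and suppose that $\MA(u)=f\mu$. Put $F_u=\log f$. Since $(f\log f)^-\le-\chi f+e^\chi$, Lemma~\ref{lem:chi} gives
\begin{equation}\label{eq:neg}
\int F_u^-\,\MA(u)\le C(1+J(u)).
\end{equation}
So $\Ent_\mu(\MA(u))=\int F_u\,\MA(u)$ is well defined in $(-\infty,\infty]$. We set it to $+\infty$ if $\MA(u)$ is not absolutely continuous. The Mabuchi functional is
\begin{equation}\label{eq:M}
M(u)=\Ent_\mu(\MA(u))-J_\theta(u).
\end{equation}
It is strongly lower semicontinuous, because $\Ent_\mu(m)=\Ent_{e^\chi\mu}(m)+\int\chi\,m$ and $e^\chi\mu$ is finite. For $\sup u=0$ we introduce the \emph{size}
\begin{equation}\label{eq:size}
\cS(u)=\int(F_u^+-u)\,\MA(u)\le M(u)+C(1+J(u)).
\end{equation}

\begin{definition}\label{def:cscK}
A potential $u\in\cE^1$ with $\sup u=0$ defines a \emph{singular cscK metric} if $\omega_u$ is a smooth K\"ahler metric on $X^\circ$ with scalar curvature $\bar\theta$, that is $\Delta_uF_u=\tr_u\theta-\bar\theta$, and if for every $\sigma>0$ there is $C_\sigma$ with
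\[
u\ge\sigma\rho-C_\sigma,\qquad|F_u|\le-\sigma\rho+C_\sigma\qquad\text{on }X^\circ .
\]
\end{definition}

Let $\cG$ be the set of $w\in\cE^1$ with $\sup w=0$ such that $\MA(w)$ is a smooth positive volume form on $Y$. For $w\in\cG$ and $\eps>0$, let $w^\eps$ be the smooth $\omega_\eps$-psh function with $\MA(w^\eps)=\MA(w)$ and $\sup w^\eps=0$. The $w^\eps$ are uniformly bounded, and they converge to $w$ in $C^\infty_{\rm loc}(X^\circ)$ as $\eps\to0$ \cite[Section 5]{BEGZ10}.

\begin{lemma}\label{lem:dense}
If $\sup u=0$ and $M(u)<\infty$, there are $w_j\in\cG$ with $w_j\to u$ strongly and $M(w_j)\to M(u)$.
\end{lemma}

\begin{proof}
Write $m=\MA(u)=f\mu$, and let $m_j=c_j\min(f,j)\mathbf 1_{\{\rho>-j\}}\mu$ have mass one. Then $c_j\searrow1$, and the entropies converge by dominated convergence. Let $\MA(u_j)=m_j$ with $\sup u_j=0$. Since $m_j\le c_jm$,
\[
E^*(m_j)\le E(u_j)-c_j\int u_j\,m\le E^*(m)+(c_j-1)\big(E^*(m)+J(u_j)\big).
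\]
By (F4), $\limsup E^*(m_j)\le E^*(m)$. So $u_j\to u$ strongly by (F3).

We may therefore assume that $m$ has bounded density with respect to $dV$. Approximate this density almost everywhere by uniformly bounded smooth positive ones. The entropies converge because $\log|s_i|$ is integrable. The potentials converge strongly because a bound on $\Ent_{dV}$ gives strong compactness \cite[Theorem 2.17]{BBEGZ19}.
\end{proof}

\section{Uniform estimates for the damped equations}\label{sec:est}

Let $\gamma$ be a smooth closed form on $X$ with $0\le\gamma\le\omega$. By (F2) and (F4), we can fix $A\ge K_0+1$, independent of $\gamma$, such that $J_{\theta-\gamma+A\omega}$ is bounded below on $\cE^1$. Put
\[
\Lambda_\eps=\theta-\gamma+A\omega_\eps\ge0,\qquad\theta_{\eps,t}=t\Lambda_\eps-A\omega_\eps\quad(0\le t\le1).
\]
Then $\pm\theta_{\eps,t}\le K\omega_\eps$ with $K=A+K_0+1$. Fix $\beta_0\in(0,\frac15]$ such that $b_i\ge\beta_0d_i$ for every non-exceptional $D_i$. For $\beta\in[0,\beta_0]$ and $\eps\in(0,1]$ let
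\[
\mu_{\beta,\eps}=\prod(|s_i|^2+\eps)^{\beta d_i-b_i}\,dV .
\]
As $\eps\to0$, these volume forms converge to the damped measure $e^{\beta\rho}\mu$. For $\beta>0$ we study smooth solutions on $Y$ of
\begin{equation}\label{eq:sys}
\MA(u)=e^F\mu_{\beta,\eps},\qquad\Delta_uF=\tr_u\theta_{\eps,t}-\bar\theta_{\eps,t},\qquad\sup u=0,
\end{equation}
where $\omega_u=\omega_\eps+\ddc u>0$. We write $m=\MA(u)$ and define the size of a solution by
\[
\cS(u,F)=\int\big((F+\beta\rho)^+-u\big)\,m .
\]
A constant is \emph{uniform} if it does not depend on $\beta,\eps,t,\gamma$.

\subsection{The $C^0$-estimate with small poles}

The use of auxiliary Monge--Amp\`ere equations is due to Chen--Cheng \cite{CC21a}; see also \cite{PTT23,Liu26}.

\begin{theorem}\label{thm:C0}
Let $(u,F)$ solve \eqref{eq:sys} with $\cS(u,F)\le H$.
\begin{enumerate}
\item[(i)] If $\beta\le\sigma\le\frac15$, then $u\ge\sigma\rho-C$ and $|F|\le-5\sigma\rho+C$, with a uniform constant $C=C(H,\sigma)$.
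\item[(ii)] $\|u\|_\infty+\|F\|_\infty\le C(H,\beta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove the inequalities in (i) both for $\sigma\in[\beta,\frac15]$ and for $\sigma=0$. In the second case, which is (ii), the constants may depend on $\beta$. Put $B=K+3$ and $f_r=F+r\rho-Bu$. Two properties hold in both cases.
\begin{enumerate}
\item[(a)] The density of $e^{\sigma\rho}\mu_{\beta,\eps}$ is bounded in $L^p$ for some $p>1$. Indeed, it is at most $C\prod|s_i|^{2(\sigma+\beta)d_i-2}$.
\item[(b)] $m\{f_\sigma>k\}\to0$ as $k\to\infty$, at a controlled rate. For $\sigma\ge\beta$ this follows from $\int f_\sigma^+m\le BH$. For $\sigma=0$ write $f_0=f_\beta-\beta\rho$ and use Lemma~\ref{lem:chi}.
\end{enumerate}

Let $C_1=n(K+B)$. For $r\in[0,1]$, the inequality $\ddc\rho\ge-\omega_\eps$ gives $\Delta_uf_r\ge-C_1+\tr_u\omega_\eps$ on $X^\circ$, and on all of $Y$ if $r=0$. If $r>0$, then $f_r\to-\infty$ along $D$. Hence, for a smooth K\"ahler potential $\psi$ and $\lambda\in(0,1]$, the maximum principle and the arithmetic-geometric mean inequality give
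\begin{equation}\label{eq:max}
\MA(\psi)\le\Big(\frac{C_1}{n\lambda}\Big)^nm\quad\text{at every maximum point of }f_r+\lambda\psi .
\end{equation}

\smallskip\noindent\textbf{Upper bound for $F$.}
By (a), (F7) and H\"older's inequality, we can fix $\lambda\in(0,1]$ and $p'>1$ such that $e^{-2\lambda\psi}e^{\sigma\rho}\mu_{\beta,\eps}$ has bounded $L^{p'}$ density for every $\psi\in\PSH(\omega_\eps)$ with $\sup\psi=0$. Let $N=1+(C_1/n\lambda)^n$. By (b), choose $k$ with $m\{f_\sigma>k\}\le1/(2N)$. Take a smooth function $0\le\eta\le1$, supported in $\{f_\sigma>k\}$ and equal to $1$ on $\{f_\sigma\ge k+1\}$. Solve
\[
\MA(\psi_1)=N\eta\,m+\Big(1-N\int\eta\,m\Big)m,\qquad\sup\psi_1=0 .
\]
By \eqref{eq:max}, the maximum of $f_\sigma+\lambda\psi_1$ is attained where $f_\sigma<k+1$. So $f_\sigma\le k+1-\lambda\psi_1$ everywhere. It follows that
\[
e^{f_{3\sigma}}m=e^{2f_\sigma+Bu}e^{\sigma\rho}\mu_{\beta,\eps}\le Ce^{-2\lambda\psi_1}e^{\sigma\rho}\mu_{\beta,\eps}.
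\]
The left side is thus a continuous volume form with bounded $L^{p'}$ density. Add $dV$ to it, smooth the result and normalize. By (F6) we obtain a smooth potential $\psi_2$ with $\|\psi_2\|_\infty\le C$ and $\MA(\psi_2)\ge c\,e^{f_{3\sigma}}m$. By \eqref{eq:max}, $f_{3\sigma}\le C$ at the maximum of $f_{3\sigma}+\psi_2$, and hence everywhere:
\begin{equation}\label{eq:Fup}
F\le Bu-3\sigma\rho+C .
\end{equation}

\smallskip\noindent\textbf{Lower bound for $u$.}
In the same way, (a) gives a smooth potential $\psi_3$ with $\|\psi_3\|_\infty\le C$ and $\MA(\psi_3)\ge c\,e^{\sigma\rho}\mu_{\beta,\eps}$. Let $\kappa=4\sigma/B\le\sigma$. At a minimum point of $u-\kappa\rho-(1-\kappa)\psi_3$ we have $\omega_u\ge(1-\kappa)\omega_{\psi_3}$, so $F\ge\sigma\rho-C$ there. By \eqref{eq:Fup}, $u-\kappa\rho\ge-C$ at that point, and hence everywhere:
\begin{equation}\label{eq:ulow}
Bu\ge4\sigma\rho-C .
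\end{equation}

\smallskip\noindent\textbf{Lower bound for $F$.}
The function $\Psi=F+Bu-\psi_3-5\sigma\rho$ satisfies $\Delta_u\Psi\le C_1-\tr_u\omega_{\psi_3}$. At its minimum, $\MA(\psi_3)\le Cm$, so $F\ge\sigma\rho-C$ there. With \eqref{eq:ulow} this gives $\min\Psi\ge-C$. Since $u\le0$, we conclude that $F\ge5\sigma\rho-C$.
\end{proof}

\subsection{The weighted $W^{2,p}$-estimate}

We follow the integral method of \cite{CC21a}, with $\rho$ as a barrier as in \cite{PT26,Liu26}. Put $Q=\tr_{\omega_Y}\omega_u$.

\begin{theorem}\label{thm:W2p}
Let $(u,F)$ solve \eqref{eq:sys} with $\cS(u,F)\le H$. For $p\ge1$ and a compact set $Z\subset X^\circ$, there is a uniform bound $\int_ZQ^p\omega_Y^n\le C(H,p,Z)$. Moreover, $\int_YQ^p\omega_Y^n\le C(H,p,\beta,\eps)$.
\end{theorem}

\begin{proof}
Write $\omega_u^n=e^{F+g}\omega_Y^n$ and $\Delta_Y=\tr_{\omega_Y}\ddc$. By Theorem~\ref{thm:C0}(i) and the formula for $\mu_{\beta,\eps}$, there is a uniform $N$ with
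\[
u\ge\tfrac12\rho-C,\qquad|F|+|g|\le-N\rho+C,\qquad|\Delta_Yg|\le Ce^{-N\rho}.
\]
Let $a=p+1$, let $b$ be a large constant independent of $p$, and set
\[
\Phi=F+b(u-\rho),\qquad W=e^{-a\Phi}Q,\qquad\Gamma=-a\Phi+F+g .
\]
On $X^\circ$ we have $\omega_\eps+\ddc\rho=(1+\eps)\omega_Y$. Hence $\Delta_u\Phi\le Cb-(b-C)\tr_u\omega_Y$. The Aubin--Yau inequality reads $\Delta_u\log Q\ge-C\tr_u\omega_Y+Q^{-1}\Delta_Y(F+g)$. For large $b$ these give
\[
\Delta_u\log W\ge\tr_u\omega_Y-Cab+Q^{-1}\Delta_Y(F+g).
\]
Also $p(F+g)=-\Gamma+ag-ab(u-\rho)$ and $\Delta_Y(u-\rho)\le Q$, so
\[
p\,\Delta_Y(F+g)\ge-\Delta_Y\Gamma-Cae^{-N\rho}-abQ .
\]
The functions $W^p$ and $W^{p-1}e^\Gamma$ are smooth multiples of $e^{pab\rho}$, which vanishes to high order on $D$. So we may integrate by parts. Using $W^pQ^{-1}\omega_u^n=W^{p-1}e^\Gamma\omega_Y^n$ and $|\cdot|^2_{\omega_Y}\le Q|\cdot|^2_{\omega_u}$, we get
\begin{align*}
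-\int W^pQ^{-1}\Delta_Y\Gamma\,\omega_u^n
&=\int W^{p-1}e^\Gamma\big(|\partial\Gamma|_{\omega_Y}^2+(p-1)\operatorname{Re}\langle\partial\log W,\partial\Gamma\rangle_{\omega_Y}\big)\omega_Y^n\\
&\ge-\frac{(p-1)^2}4\int W^p|\partial\log W|_{\omega_u}^2\,\omega_u^n .
\end{align*}
Insert these inequalities into $\int W^p(\Delta_u\log W+p|\partial\log W|^2_{\omega_u})\,\omega_u^n=0$. The gradient term is absorbed, and we obtain
\begin{equation}\label{eq:W}
\int W^p\,\tr_u\omega_Y\ \omega_u^n\le C_p\int W^p\big(1+Q^{-1}e^{-N\rho}\big)\omega_u^n .
\end{equation}

Now $\tr_u\omega_Y\ge(Qe^{-F-g})^{1/(n-1)}$. So there is $N_1$, independent of $b$ and $p$, such that on $\{Q\ge C_p'e^{-N_1\rho}\}$ the right integrand of \eqref{eq:W}, including the factor $C_p$, is at most half of the left one. On the complement it is at most $C_p''e^{-p(a\Phi+N_2\rho)}\omega_Y^n$, with $N_2$ independent of $b$ and $p$. Since $\Phi\ge(N-\frac b2)\rho-C$, this is bounded once $b\ge2(N+N_2)$. Hence the left side of \eqref{eq:W} is bounded. On $Z$ the functions $\Phi,F,g$ are bounded and $\tr_u\omega_Y\ge c$, which proves the first claim.

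For the second claim, repeat the argument with $0$ in place of $\rho$ and $\omega_\eps$ in place of $\omega_Y$, using Theorem~\ref{thm:C0}(ii).
\end{proof}

\subsection{Interior estimates of higher order}

\begin{theorem}\label{thm:high}
Let $(u,F)$ solve \eqref{eq:sys} with $\cS(u,F)\le H$. On each compact set $Z\subset X^\circ$ we have $\omega_u\ge c\,\omega_Y$, and $u,F$ are bounded in every $C^l(Z)$. The bounds depend only on $H$, $Z$, $l$ and on bounds for finitely many derivatives of $\gamma$. For fixed $\beta,\eps,\gamma$ the same holds with $Z=Y$.
\end{theorem}

\begin{proof}
This is the local estimate of \cite{CC21a}. We include the argument because our equation is twisted.

On a coordinate ball write $\omega_u=\frac i{2\pi}g_{j\bar k}dz^j\wedge d\bar z^k$ and $\theta_{\eps,t}=\ddc\ell$, and put $h=F-\ell$. Then $h$ is bounded, $\Delta_uh$ is a bounded constant, and $\log\det(g_{j\bar k})=h+h_0$, where $h_0$ has bounded derivatives of all orders. Let $q=\sum g_{j\bar j}$ and $q^*=\sum g^{j\bar j}\le Cq^{n-1}$. Both are bounded below by a positive constant, and both are bounded in every $L^p$ by Theorem~\ref{thm:W2p}.

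In the Bochner formula for $|\partial h|^2$ we have $\Ric=-\ddc h-\ddc h_0$. The term containing $\ddc h$ cancels against a derivative of the weight $e^{h/2}$, leaving
\[
e^{-h/2}\Delta_u\big(e^{h/2}|\partial h|^2\big)\ge\big|\nabla\partial h+\tfrac12\partial h\otimes\partial h\big|^2+|\partial\bar\partial h|^2-Cq^*|\partial h|^2 ,
\]
with norms taken in $\omega_u$. Concavity of $\log\det$ gives $\Delta_uq\ge-q|\partial\bar\partial h|-C$. So $w=e^{h/2}|\partial h|^2+q$ satisfies
\[
\Delta_uw\ge-C(q+q^*)w .
\]
Testing the equation for $h$ against $\zeta^2h$, with $\zeta$ a cutoff function, bounds $w$ in $L^1_{\rm loc}$.

Rescale a smaller ball to the unit ball, and let $v=(1-|z|^2)^{8n}w$. On the upper contact set of $v$ we have $|Dv|\le v/(1-|z|)$. There it follows that
\[
\Delta_uv\ge-C(q+q^*)\,v^{1-\frac1{4n}}\,w^{\frac1{4n}} .
\]
The determinant of the coefficients of $\Delta_u$ is bounded below. So the Alexandrov maximum principle \cite[Lemma 9.3]{GT} gives
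\[
\sup v\le C(\sup v)^{1-\frac1{4n}}\|q+q^*\|_{L^{4n}}\|w\|_{L^1}^{\frac1{4n}} .
\]
Thus $q$, $q^*$ and $|Dh|$ are locally bounded. A Monge--Amp\`ere equation with bounded Laplacian and positive H\"older right side has interior $C^{2,\alpha}$ estimates \cite{Wan12}. Schauder estimates for the two equations then give all higher derivatives.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Convexity, and the Mabuchi functional of a limit}

Let $P_i=\ddc\log(|s_i|^2+\eps)+\Theta_i$. A direct computation gives
\begin{equation}\label{eq:ric}
\Ric(\mu_{\beta,\eps})=\theta+\tau+\beta(\omega-\omega_Y),\qquad\tau:=\sum(b_i-\beta d_i)P_i .
\end{equation}
Up to a constant, $\cK=\Ent_{\mu_{\beta,\eps}}(\MA(\cdot))-J_{\Ric(\mu_{\beta,\eps})}$ is the usual Mabuchi functional of $(Y,\omega_\eps)$.

Let $v_s$ be the geodesic between two smooth K\"ahler potentials for $\omega_\eps$. It has bounded Laplacian \cite{Che00}, so the one-sided derivative of $E_\alpha(v_s)$ at $j=0,1$ is $\int\dot v_j\,\tr_{v_j}\alpha\,\MA(v_j)$. By \cite[Theorem 1.1 and Lemma 3.5]{BB17}, $\cK(v_s)$ is convex and
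\begin{equation}\label{eq:BB}
\cK(v_1)-\cK(v_0)\ge-\int\dot v_0\,\big(S(\omega_{v_0})-\bar S\big)\MA(v_0),
\end{equation}
where $S$ is the scalar curvature and $\bar S$ is its average.

\begin{lemma}\label{lem:tau}
Fix $\beta\in[0,\beta_0]$ and let $\eps\to0$. If the endpoints $v_0,v_1$ stay uniformly bounded, then the mass of the negative part of $\nu_\tau$ on $(0,1)$ tends to zero.
\end{lemma}

\begin{proof}
We have
\[
P_i\ge\frac{\eps}{|s_i|^2+\eps}\Theta_i\ge-Cq_\eps\,\omega_Y,\qquad q_\eps:=\sqrt\eps+\frac{-\rho}{|\log\eps|} .
\]
The second inequality is seen by separating the cases $|s_i|^2\ge\sqrt\eps$ and $|s_i|^2<\sqrt\eps$.

Let $L=\|v_1-v_0\|_\infty$. Extend the geodesic by $v_0-Ls$ for $s<0$ and by $v_1+L(s-1)$ for $s>1$. The extension is $\omega_\eps$-psh and locally uniformly bounded. So the Chern--Levine--Nirenberg inequality bounds $\int(-\rho)\,\omega_Y\wedge\Omega^n$ over $0<s<1$. Hence the negative part of each $\nu_{P_i}$ has mass $o(1)$. This settles the non-exceptional $D_i$, whose coefficients in $\tau$ are nonnegative.

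If $D_i$ is exceptional, then $\int P_i\wedge\omega_{v_j}^{n-1}=D_i\cdot[\omega_\eps]^{n-1}\to0$ for $j=0,1$. Also $\int q_\eps\,\omega_Y\wedge\omega_{v_j}^{n-1}\to0$. Hence $\int|\tr_{v_j}P_i|\,\MA(v_j)\to0$. Since $|\dot v_j|\le L$, both endpoint derivatives of $E_{P_i}(v_s)$ tend to zero. So $\nu_{P_i}((0,1))\to0$, and the total variation of $\nu_{P_i}$ tends to zero.
\end{proof}

\begin{proposition}\label{prop:convex}
The functional $M$ is convex along geodesics in $\cE^1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dense}, (F5) and lower semicontinuity, it is enough to prove the convexity inequality for the geodesic $v_s$ between $w_0,w_1\in\cG$. Let $v_s^\eps$ be the geodesic between $w_0^\eps$ and $w_1^\eps$.

Fix $\sigma\in(0,1)$. For small $\eps$, the function $(1-\sigma)v_s^\eps+\sigma\rho$ is an $\omega$-subgeodesic with boundary values at most $w_j+C\sigma$. So it is at most $v_s+C\sigma$. Likewise $(1-\sigma)v_s+\sigma\rho\le v_s^\eps+C\sigma$. Therefore $v_s^\eps\to v_s$ locally uniformly on $X^\circ$.

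Take $\beta=0$, and let $\cM_\eps=\Ent_{\mu_{0,\eps}}(\MA(\cdot))-J_\theta=\cK+J_\tau$. By Lemma~\ref{lem:tau},
\[
\cM_\eps(v_s^\eps)\le(1-s)\cM_\eps(w_0^\eps)+s\,\cM_\eps(w_1^\eps)+o(1).
\]
By dominated convergence and Lemma~\ref{lem:conv}, $\cM_\eps(w_j^\eps)\to M(w_j)$. On the left side, write $\Ent_{\mu_{0,\eps}}(m)=\Ent_{e^\chi\mu_{0,\eps}}(m)+\int\chi\,m$. The finite measures $e^\chi\mu_{0,\eps}$ converge to $e^\chi\mu$, and relative entropy is jointly lower semicontinuous. So Lemma~\ref{lem:conv} gives $\liminf\cM_\eps(v_s^\eps)\ge M(v_s)$.
\end{proof}

Put $M_\gamma=M+J_\gamma$ and $M_{\gamma,t}=M_\gamma+(1-t)J_{\Lambda_0}$.

\begin{proposition}\label{prop:compare}
Fix $\gamma$ and $\beta>0$. Let $(u_k,F_k)$ solve \eqref{eq:sys} with $\eps_k\to0$, $t_k\to t$ and bounded size. Then a subsequence converges in $C^\infty_{\rm loc}(X^\circ)$ to a pair $(u,F)$, where $u$ is bounded and $\omega$-psh, $\sup u=0$ and $F_u=F+\beta\rho$. Moreover $\cS(u_k,F_k)\to\cS(u)$, and for every $w\in\cG$,
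\begin{equation}\label{eq:compare}
M_{\gamma,t}(u)\le M_{\gamma,t}(w)+\beta\big(C_w+n\,\cS(u)\big).
\end{equation}
The constant $C_w$ depends only on $w$.
\end{proposition}

\begin{proof}
The subsequence exists by Theorems~\ref{thm:C0}(ii) and~\ref{thm:high}, and $\sup u=0$ by Hartogs' lemma. The functions $u_k,F_k$ are uniformly bounded, and the densities of $m_k=\MA(u_k)$ are bounded in $L^p$ for some $p>1$. Hence the sizes converge, and
\begin{equation}\label{eq:entlim}
\int(F_k+\beta\rho)\,m_k\longrightarrow\Ent_\mu(\MA(u)).
\end{equation}

Write $\eps=\eps_k$. Let $\cM_k=\Ent_{\mu_{\beta,\eps}}(\MA(\cdot))-J_{\theta_{\eps,t_k}}=\cK+J_\alpha$. By \eqref{eq:ric},
\[
\alpha=\big(\gamma+(1-t_k)\Lambda_\eps+\beta\omega\big)+\tau-\beta\omega_Y ,
\]
and the form in parentheses is semipositive. The system \eqref{eq:sys} says that $S(\omega_{u_k})-\bar S=\tr_{u_k}\alpha-\bar\alpha$.

Let $v_s$ be the geodesic from $u_k$ to $w^\eps$. For a closed form $\eta$ put
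\[
R(\eta)=E_\eta(w^\eps)-E_\eta(u_k)-\int\dot v_0\,\tr_{u_k}\eta\ m_k=\int_{(0,1)}(1-s)\,d\nu_\eta .
\]
Since $E$ is affine along $v_s$, \eqref{eq:BB} and Lemma~\ref{lem:tau} give
\[
\cM_k(w^\eps)-\cM_k(u_k)\ge R(\alpha)\ge-\beta R(\omega_Y)-o(1).
\]

We now bound $R(\omega_Y)$ without using a bound on $\|u_k\|_\infty$. Since $u_k\le0$, the function $u_k-s\|w^\eps\|_\infty$ is a subgeodesic below $v_s$. So $\dot v_0\ge-\|w^\eps\|_\infty$. Also $E_{\omega_Y}(w^\eps)\le0$. Hence $R(\omega_Y)\le C_w-E_{\omega_Y}(u_k)$. Next, $\ddc\rho\ge\omega_Y-\omega$, $\rho\le0$ and $u_k\le0$, so integration by parts gives
\[
\int\rho\,m_k\le\int\rho\,\big(m_k-\MA(0)\big)\le E_{\omega_Y}(u_k)-E_\omega(u_k).
\]
Finally, $-E_\omega(u_k)\le n\int(-u_k)m_k\le n\,\cS(u_k,F_k)$. Combining these inequalities,
\[
\cM_k(u_k)+\beta\int\rho\,m_k\le\cM_k(w^\eps)+\beta\big(C_w+n\,\cS(u_k,F_k)\big)+o(1).
\]
By \eqref{eq:entlim} and Lemma~\ref{lem:conv}, the left side tends to $M_{\gamma,t}(u)$. Similarly, $\cM_k(w^\eps)\to M_{\gamma,t}(w)-\beta\int\rho\,\MA(w)$. The last term is absorbed in $\beta C_w$.
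\end{proof}

\subsection{Solving the damped equations}

In this subsection we assume that $M_\gamma\ge cJ-C$ on $\cE^1$ for some $c>0$. Constants may depend on $\gamma$. The next proposition and theorem adapt the gap and fixed point argument of \cite[Section 4.2]{Liu26}.

\begin{proposition}\label{prop:gap}
There are $\beta_*>0$ and $H_*$ such that, for $\beta\in(0,\beta_*]$, every limit $u$ in Proposition~\ref{prop:compare} has $\cS(u)\le H_*$. Consequently, for such $\beta$ and for $H>H_*$, no solution of \eqref{eq:sys} has size in $[H,H+1]$ once $\eps$ is small, whatever the value of $t$.
\end{proposition}

\begin{proof}
By \eqref{eq:size}, the assumption on $M_\gamma$ and the lower bound for $J_{\Lambda_0}$, we have $\cS\le C(M_{\gamma,t}+C)$ for all $t$. Apply \eqref{eq:compare} with one fixed $w$. It gives $\cS(u)\le C'(1+\beta\,\cS(u))$, which proves the first claim. If the second claim failed along a sequence $\eps_k\to0$, there would be a limit with $\cS(u)\ge H$.
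\end{proof}

\begin{theorem}\label{thm:exist}
There is $H$ such that, for $\beta\in(0,\beta_*]$ and all $\eps$ small enough in terms of $\beta$, the system \eqref{eq:sys} has a solution with $t=1$ and size at most $H$.
\end{theorem}

\begin{proof}
Let $\mathcal B$ be the Banach space of $\phi\in C^{2,1/2}(Y)$ with $\int\phi\,dV=0$. For $\phi\in\mathcal B$, the Aubin--Yau theorem gives a unique $\omega_\eps$-K\"ahler potential $u_\phi$ with
\[
\MA(u_\phi)=e^{F_\phi}\mu_{\beta,\eps},\qquad F_\phi:=\phi+Au_\phi .
\]
Define $\cT(\phi)\in\mathcal B$ by $\Delta_{u_\phi}\cT(\phi)=\tr_{u_\phi}\Lambda_\eps-\bar\Lambda_\eps$. On bounded sets of $\mathcal B$, the usual estimates bound $u_\phi$ and $\cT(\phi)$ in $C^4$. Together with uniqueness, this shows that $\cT$ is continuous and compact. It also shows that $\cS(\phi):=\cS(u_\phi-\sup u_\phi,F_\phi)$ is continuous. If $\phi=t\cT(\phi)$, then $(u_\phi-\sup u_\phi,F_\phi)$ solves \eqref{eq:sys}, and it is smooth by elliptic regularity.

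We claim that the size at $\phi=0$ is at most a uniform constant $H_0$. Let $u=u_\phi$ for $\phi=0$, so that $m=e^{Au}\mu_{\beta,\eps}$. Jensen's inequality on a fixed ball in $X^\circ$ gives $\sup u\le C$, and so $F_\phi\le C$. By (F1) and Jensen's inequality again,
\[
E(\chi)-E(u)\le\int(\chi-u)\,m\le\frac1A\log\int e^{A\chi}\mu_{\beta,\eps}\le C .
\]
So $J(u)\le C$ by Lemma~\ref{lem:chi}, and the claim follows from (F1).

Fix $H>\max(H_0,H_*)$, and take $\eps$ as in Proposition~\ref{prop:gap}. By Theorem~\ref{thm:high}, there is $R$ such that $\|\phi\|\le R$ whenever $\phi=t\cT(\phi)$ with $t\in[0,1]$ and $\cS(\phi)\le H+1$. Let $\eta:\mathbb R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
\[
t(\phi)=\eta\big(\cS(\phi)-H\big)\,\eta\big(\|\phi\|-R\big).
\]
The map $\phi\mapsto t(\phi)\cT(\phi)$ is continuous and has relatively compact image. By Schauder's theorem it has a fixed point $\phi$.

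If $\cS(\phi)\ge H+1$, then $t(\phi)=0$ and $\phi=0$, which contradicts the claim. So $\cS(\phi)<H+1$. Then $\|\phi\|\le R$, and Proposition~\ref{prop:gap} gives $\cS(\phi)<H$. Therefore $t(\phi)=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}

We prove a uniform version.

\begin{theorem}\label{thm:reg2}
Let $v$ be a minimizer with $\sup v=0$. Then $v$ defines a singular cscK metric. The constants $C_\sigma$, the local $C^l$ bounds for $v$ on $X^\circ$ and the local positive lower bounds for $\omega_v$ depend on $v$ only through an upper bound for $J(v)$.
\end{theorem}

\begin{proof}
By (F8), choose smooth K\"ahler potentials $v_j$ on $X$ with $I(v,v_j)\to0$. Choose $r_j\in(0,1)$ so small that $\gamma_j=r_j\omega_{v_j}$ satisfies $\gamma_j\le\omega$ and $\gamma_j\to0$ in $C^\infty(Y)$. Since $M$ is bounded below, (F3) and (F4) give $M_{\gamma_j}\ge c_jJ-C_j$ with $c_j>0$.

Apply Theorem~\ref{thm:exist} with $\gamma=\gamma_j$, and let $\eps\to0$. For each small $\beta$ we get a limit of size at most $H_*(\gamma_j)$ which satisfies \eqref{eq:compare} with $t=1$. By Lemma~\ref{lem:dense}, we can choose first $w\in\cG$ and then $\beta=\beta_j\le1/j$ so that this limit $u_j$ satisfies
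\[
M_{\gamma_j}(u_j)\le M_{\gamma_j}(v)+r_j/j .
\]
By (F4), this implies
\[
M(u_j)-M(v)+\frac{r_j}{n+1}I(u_j,v_j)\le r_j\big(I(v,v_j)+1/j\big).
\]
Both terms on the left, $M(u_j)-M(v)$ and the multiple of $I(u_j,v_j)$, are nonnegative. So $M(u_j)\to M(v)$ and $I(u_j,v_j)\to0$. By (F3), $u_j\to v$ strongly. By \eqref{eq:size},
\[
\limsup\cS(u_j)\le\inf M+C(1+J(v)).
\]

For each $j$, the sizes of the smooth solutions converging to $u_j$ tend to $\cS(u_j)$. So Theorems~\ref{thm:C0}(i) and~\ref{thm:high} apply to $u_j$ and $F_{u_j}-\beta_j\rho$ for large $j$, with constants that depend only on this last bound. Hence $u_j\to v$ in $C^\infty_{\rm loc}(X^\circ)$. Since $\beta_j\to0$, the estimates of Theorem~\ref{thm:C0}(i) hold for $v$ and $F_v$ for every $\sigma\in(0,\frac15]$. On $X^\circ$ we have
\[
\Delta_{u_j}(F_{u_j}-\beta_j\rho)=\tr_{u_j}(\theta-\gamma_j)-(\bar\theta-\bar\gamma_j),
\]
and the limit of this equation is the cscK equation for $v$.
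\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $u_s$ be the geodesic between two minimizers. By Proposition~\ref{prop:convex}, each $u_s$ is a minimizer. Since $u_s$ is convex in $s$ and $E(u_s)$ is affine, both $|\sup u_s|$ and $J(u_s)$ are bounded. So the estimates of Theorem~\ref{thm:reg2} hold uniformly in $s\in[0,1]$. Write $m_s=\MA(u_s)$ and $F=F_{u_s}$.

\begin{lemma}\label{lem:smooth}
The function $u_s(x)$ is smooth on $(0,1)\times X^\circ$, and $\ddot u=|\partial\dot u|^2_{\omega_{u_s}}$ there.
\end{lemma}

\begin{proof}
The function is locally bounded and convex in $s$. So $s\mapsto u_s$ is locally Lipschitz on $(0,1)$ with values in $C^0_{\rm loc}(X^\circ)$. The potentials $u_s$ and $u_{s'}$ have the same constant scalar curvature. Average the linearized scalar curvature operator along the line segment between them. This shows that $u_s-u_{s'}$ solves a homogeneous linear equation of order four, which is locally uniformly elliptic and has coefficients bounded in $C^\infty_{\rm loc}$. By interior estimates, $s\mapsto u_s$ is locally Lipschitz with values in every $C^l_{\rm loc}(X^\circ)$.

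Over $X^\circ$ we have $\Omega^{n+1}=0$, by continuity along decreasing sequences. Mollify $u$ in $s$. The spatial derivatives converge locally uniformly, $\partial\dot u$ converges in $L^2_{\rm loc}$, and the nonnegative measures $\ddot u$ converge weakly. So $\Omega^{n+1}=0$ becomes $\ddot u=|\partial\dot u|^2$ in the sense of distributions. The right side is locally bounded in $s$ with values in every $C^l_{\rm loc}$. Iterating the equation gives smoothness.
\end{proof}

Let $f=\dot u$, and let $\xi=g^{j\bar k}f_{\bar k}\partial_j$ be its $(1,0)$-gradient for $\omega_{u_s}$. For a form $\alpha=\frac i{2\pi}\alpha_{j\bar k}dz^j\wedge d\bar z^k$ write $\alpha[\xi]=\alpha_{j\bar k}\xi^j\bar\xi^k$. Put $\cV=\partial_s-\xi$. The geodesic equation and its $\bar\partial$-derivative give
\begin{equation}\label{eq:leaf}
\cV f=\bar\cV f=0,\qquad\bar\cV\xi^j=0 .
\end{equation}
The Laplacian along the leaves of the Monge--Amp\`ere foliation is therefore
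\[
\cL\phi:=\bar\cV\cV\phi=\ddot\phi-2\operatorname{Re}\xi(\dot\phi)+(\ddc\phi)[\xi].
\]
Since $\dot m_s=(\Delta_{u_s}f)\,m_s$, we have
\[
\frac d{ds}\int\phi\,m_s=\int\cV\phi\,m_s=\int\bar\cV\phi\,m_s
\]
whenever $\phi$ has compact support in the $X^\circ$ direction. We write $\iint$ for integration against $m_s\,ds$ over $(0,1)\times X^\circ$. Then $\iint\phi\,\cL\psi=\iint\psi\,\cL\phi$ if $\phi$ has compact support.

Let $L=\log\det(g_{j\bar k})$. Then $\dot L=\Delta_{u_s}f$ and $\ddot L=\Delta_{u_s}|\partial f|^2-|\partial\bar\partial f|^2$. The Bochner formula now gives the classical identity $\cL L=|\bar\partial\xi|^2$ (see \cite{CT08}). Also $\cL u=-\omega[\xi]$. So, with $\Phi=F+K_0u$ and $\alpha=K_0\omega-\theta\ge0$,
\begin{equation}\label{eq:bochner}
|\bar\partial\xi|^2=\cL\Phi+\alpha[\xi].
\end{equation}
By Theorem~\ref{thm:reg2} and \eqref{eq:size}, \eqref{eq:neg}, we have, uniformly in $s$,
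\begin{equation}\label{eq:Phi}
\int|\Phi|\,m_s\le C,\qquad\delta_N:=\frac1N\sup_{s}\ \sup_{\{-2N\le\rho\le-N\}}|\Phi|\longrightarrow0\quad(N\to\infty).
\end{equation}

Let $\alpha'$ be a smooth closed semipositive form on $X$, and let $0\le a\in C_c^\infty(0,1)$. Then
\begin{equation}\label{eq:lsc}
\iint a\,\alpha'[\xi]\le\int_0^1a''(s)\,E_{\alpha'}(u_s)\,ds<\infty .
\end{equation}
To see this, apply (F5) to bounded geodesics decreasing to $u_s$. Their energies $E_{\alpha'}$ converge. Over $X^\circ$ their measures $V_0^{-1}\alpha'\wedge\Omega^n$ converge weakly to that of $u_s$, which is $\alpha'[\xi]\,m_s\,ds$ after integration over the circle. Mass can only be lost in the limit.

\begin{proposition}\label{prop:holo}
We have $\bar\partial\xi=0$ on $(0,1)\times X^\circ$.
\end{proposition}

\begin{proof}
Fix $0\le a\in C_c^\infty(0,1)$ and $\kappa\in C_c^\infty(\mathbb R)$ with $0\le\kappa\le1$. Let $k$ be a primitive of $\kappa$; it is bounded.

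\smallskip\noindent\textbf{Spatial cutoffs.}
Let $\zeta_N=\zeta(\rho/N)$, where $0\le\zeta\le1$ is smooth, vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. Let $h$ be a smooth convex function with $0\le h'\le1$, which vanishes on $(-\infty,-3]$ and has $h',h''>0$ on $[-2,-1]$. Then $\rho_N=Nh(\rho/N)$ has compact support in $X^\circ$, and
\[
\omega_N:=\omega+\ddc\rho_N=(1-h')\,\omega+h'\omega_Y+\frac{h''}N\,d\rho\wedge\dc\rho\ge0 .
\]
It follows that
\begin{equation}\label{eq:cut}
\big|(\ddc\zeta_N)[\xi]\big|+|\xi(\zeta_N)|^2\le\frac CN\,\omega_N[\xi],
\end{equation}
and the left side is supported in $\{-2N\le\rho\le-N\}$.

\smallskip\noindent\textbf{A bound independent of $N$.}
By \eqref{eq:leaf},
\begin{gather*}
\frac d{ds}\int\kappa(f)\rho_N\,m_s=-\int\kappa(f)\,\xi(\rho_N)\,m_s=\int k(f)\,\Delta_{u_s}\rho_N\,m_s,\\
\frac{d^2}{ds^2}\int\kappa(f)\rho_N\,m_s=\int\kappa(f)\,(\ddc\rho_N)[\xi]\,m_s .
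\end{gather*}
The first derivative is bounded by $2n\|k\|_\infty$, because
\[
\int|\Delta_{u_s}\rho_N|\,m_s\le\int\tr_{u_s}(\omega_N+\omega)\,m_s=2n .
\]
Choose $0\le a_1\in C_c^\infty(0,1)$ with $a_1\ge a+|a'|$. Integrating once by parts in $s$, and using \eqref{eq:lsc} for $\omega$, we obtain
\begin{equation}\label{eq:key}
\iint a_1\,\kappa(f)\,\omega_N[\xi]\le2n\|k\|_\infty\|a_1'\|_{L^1}+\iint a_1\,\omega[\xi]\le C ,
\end{equation}
with $C$ independent of $N$. This is the step which needs the cutoff in the velocity $f$.

\smallskip\noindent\textbf{Integration by parts.}
Test \eqref{eq:bochner} against $\phi=a\,\kappa(f)\,\zeta_N$. By \eqref{eq:leaf},
\[
\cL\phi=\kappa(f)\Big(a''\zeta_N-2a'\operatorname{Re}\xi(\zeta_N)+a\,(\ddc\zeta_N)[\xi]\Big).
\]
By \eqref{eq:Phi}, \eqref{eq:cut} and \eqref{eq:key}, the third term contributes $O(\delta_N)$ to $\iint\Phi\,\cL\phi$. By the Cauchy--Schwarz inequality, the second term contributes at most
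\[
C\Big(\iint a_1\kappa(f)\,|\xi(\zeta_N)|^2\Big)^{1/2}\Big(N\delta_N\iint|\Phi|\Big)^{1/2}=O\big(\sqrt{\delta_N}\big).
\]
Let $N\to\infty$, and then let $\kappa$ increase to $1$. Fatou's lemma, dominated convergence and \eqref{eq:lsc} give
\[
\iint a\,|\bar\partial\xi|^2\le\int_0^1a''(s)\Big(\int\Phi\,m_s+E_\alpha(u_s)\Big)ds .
\]
Since $\int u_s\,m_s+E_\omega(u_s)=(n+1)E(u_s)$, the expression in parentheses equals
\[
M(u_s)+\big((n+1)K_0-\bar\theta\big)E(u_s).
\]
This is an affine function of $s$, so the right side vanishes.
\end{proof}

\begin{proof}[Proof of \textup{Theorem~\ref{thm:main}}]
By Proposition~\ref{prop:holo} and \eqref{eq:leaf}, $\xi$ is a holomorphic vector field on $X^\circ$ which does not depend on $s$. Let $\varphi_r$ be the local flow of $\operatorname{Re}\xi=\frac12(\xi+\bar\xi)$. The Lie derivative of $\omega_{u_s}$ along this field is $\ddc f=\partial_s\omega_{u_s}$. Hence
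\begin{equation}\label{eq:flow}
\omega_{u_{s+r}}=\varphi_r^*\omega_{u_s}\qquad(0<s<s+r<1)
\end{equation}
along trajectories which stay in $X^\circ$.

Consider a general point $x_0$ of a component $\{z_1=0\}$ of $\Delta$, with coefficient $b>0$. Near $x_0$ the space $X$ is smooth. By the lower bound for $F$, the density of $m_s$ there is at least $c|z_1|^{-b}$. So \eqref{eq:lsc} shows that $\xi$ is square integrable near $x_0$, and therefore it extends holomorphically.

Suppose that $\xi$ is not tangent to $\{z_1=0\}$ at $x_0$. Then $\varphi_r(x_0)\in X^\circ$ for small $r>0$. The points near $x_0$ whose trajectories meet $\{z_1=0\}$ lie in a real hypersurface. So, by continuity, \eqref{eq:flow} holds at all points of $X^\circ$ near $x_0$. The density of $m_{s+r}$ is then bounded near $x_0$, which contradicts the lower bound above. Thus $\xi$ is tangent to $\Delta$.

The field $\xi$ is now holomorphic outside an analytic set of codimension at least two. Since $X$ is normal, it extends to $X$. Since $X$ is compact, $\varphi_r$ is a one-parameter subgroup of $\Aut_0(X,\Delta)$. It preserves $X^\circ$, so \eqref{eq:flow} holds on all of $X^\circ$. Let $s\to0$ and $s+r\to1$. We get $\omega_{u_1}=\varphi_1^*\omega_{u_0}$ on $X^\circ$. The equality holds on $X$, because finite energy currents put no mass on proper analytic subsets.
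\end{proof}

\section{Failure of properness}\label{sec:ex}

\subsection{A criterion for minimality}

\begin{proposition}\label{prop:crit}
Let $u\in\cE^1$ with $\sup u=0$. Suppose that $\omega_u$ is a smooth cscK metric on $X^\circ$ with $\pm\Ric(\omega_u)\le C\omega_u$, and that $Cu-C\le F_u\le C$. Then $u$ is a minimizer.
\end{proposition}

\begin{proof}
We may assume $C\ge K_0$. Since $\ddc F_u=\theta-\Ric(\omega_u)$, the function $(F_u+Cu)/2C$ extends to an $\omega$-psh function which is at least $u-1$. So $F_u$ is a linear combination of two elements of $\cE^1$, and (F2) applies to it. In particular $M(u)<\infty$, and the scalar curvature equals $\bar\theta$.

Let $u_s$ be the geodesic from $u$ to some $w\in\cG$. Put $m=\MA(u)$, $m_s=\MA(u_s)$ and $h_s=(u_s-u)/s$. Then $-\|w\|_\infty\le h_s\le-u$, and $h_s$ decreases to a limit $h_0$ as $s\searrow0$. Proposition~\ref{prop:convex} and integration by parts give
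\begin{equation}\label{eq:slope}
s\big(M(w)-M(u)\big)\ge M(u_s)-M(u)=\Ent_m(m_s)+s\int h_s\,\sigma_s,
\end{equation}
where
\[
V_0\,\sigma_s=\frac{\bar\theta}{n+1}\sum_{j=0}^n\omega_{u_s}^j\wedge\omega_u^{n-j}-\Ric(\omega_u)\wedge\sum_{j=0}^{n-1}\omega_{u_s}^j\wedge\omega_u^{n-1-j}.
\]
We have $|\sigma_s|\le C\lambda_s$, where $\lambda_s=V_0^{-1}\sum_{j=0}^n\omega_{u_s}^j\wedge\omega_u^{n-j}$. So $\int h_s\sigma_s$ is bounded, and $\Ent_m(m_s)=O(s)$. By Pinsker's inequality, $m_s\to m$ in total variation.

The mixed Monge--Amp\`ere inequality \cite{Din09} gives $\omega_{u_s}^j\wedge\omega_u^{n-j}\ge V_0(m_s/m)^{j/n}m$, and the left side has mass $V_0$. Hence $\lambda_s\to(n+1)m$ in total variation. By (F2), $\int u\,\lambda_s\to(n+1)\int u\,m$, so $(1-u)\lambda_s$ also converges in total variation.

On $X^\circ$ we have $u_s\to u$ locally uniformly, so $\sigma_s\to(\bar\theta-S(\omega_u))\,m=0$ weakly there. For every $h\in C_c(X^\circ)$ it follows that
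\[
\limsup_{s\to0}\Big|\int h_s\,\sigma_s\Big|\le C\int|h_0-h|\,m .
\]
The right side can be made arbitrarily small. Since $\Ent_m(m_s)\ge0$, \eqref{eq:slope} gives $M(w)\ge M(u)$. We conclude by Lemma~\ref{lem:dense}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ex}}

We use the Calabi ansatz; see \cite{ACGT08} and \cite[Section 2]{TZ26} for the formulas. Momentum profiles with a zero of higher order were considered by Sz\'ekelyhidi \cite{Sze06}. Here the zero is placed at a cone singularity, where there is so little volume that the energy stays finite.

\smallskip\noindent\textbf{The variety.}
Let $\mathsf A$ be an abelian threefold with a very ample, projectively normal line bundle $L_{\mathsf A}$, and let $\eta_0\in c_1(L_{\mathsf A})$ be the flat metric. Let $C_1$ and $C_2$ be curves of genus $25$ and $37$. Give them constant curvature forms $\eta_1,\eta_2$ of area one, so that $\Ric(\eta_1)=-48\eta_1$ and $\Ric(\eta_2)=-72\eta_2$.

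On $Z=\mathsf A\times C_1\times C_2$ take exterior tensor products $N$ and $N_0$, with curvatures $\eta_0+\eta_1-\eta_2$ and $\eta_1+2\eta_2$, where $N_0$ is pulled back from $C_1\times C_2$. Then $N_0$ is semiample and $N_0\otimes N$ is ample. So $\mathcal O(1)$ is semiample on $Y=\mathbb P(N_0\oplus(N_0\otimes N))$, and it defines a contraction $\pi:Y\to X$ onto a normal variety with an ample $\mathbb Q$-line bundle $L$. The map $\pi$ contracts the zero section $D\cong Z$ of $N^{-1}\subset Y$ onto $C_1\times C_2$. Along $\pi(D)$, the variety $X$ is locally the product of a bidisc and the affine cone over $(\mathsf A,L_{\mathsf A})$. Thus $K_Y+D=\pi^*K_X$, and $X$ is lc but not klt.

The map $\pi$ is the blow-up of $X_{\rm sing}$, so $\Aut_0(X)$ acts on $Y$ and preserves $D$. It acts on $Z$ by translations of $\mathsf A$ which preserve the normal bundle $N^{-1}$. Since $L_{\mathsf A}$ is ample, this action is trivial. Finally $H^0(Z,N^{\pm1})=0$, and so $G=\Aut_0(X)=\mathbb C^*$.

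\smallskip\noindent\textbf{The metric.}
Let $t$ be the logarithm of the squared norm on $N^{-1}$. Let $\psi(t)$ be convex with $x=\psi'(t)$ ranging over $(0,1)$, and consider
\[
\eta_1+2\eta_2+\ddc\psi(t)=x\eta_0+(1+x)\eta_1+(2-x)\eta_2+dx\wedge\dc t .
\]
Its normalized volume form pushes forward to $c_0\,p(x)\,dx$, where $p=x^3(1+x)(2-x)$ and $c_0^{-1}=\int_0^1p$. Let $g(x)$ be the Legendre transform of $\psi$, and put $P=p/g''$ and $y=P'/p$. Then
\begin{gather*}
\Ric=-48\eta_1-72\eta_2-y\,(\eta_0+\eta_1-\eta_2)-y'\,dx\wedge\dc t,\\
S=-\frac{48}{1+x}-\frac{72}{2-x}-\frac{P''}p .
\end{gather*}
Choose $P=2x^6(1-x)$. Then
\[
P''=60x^4-84x^5=p\Big(84-\frac{48}{1+x}-\frac{72}{2-x}\Big),
\]
so $S=-84$. Since $P(1)=0$ and $P'(1)=-p(1)$, the metric extends smoothly across the section at infinity. Let $u$ be its potential, with $\sup u=0$.

The form given by $\psi_0=\log(1+e^t)$ is smooth on $Y$, so $u-(\psi-\psi_0)$ is bounded. As $x\to0$ we have $g''\sim x^{-3}$. Hence
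\[
u\sim-1/x,\qquad F_u=6\log x+O(1),\qquad y=O(x^2),\qquad y'=O(x).
\]
The potential $u$ has full mass, and $\int_0^1x^{-1}p\,dx<\infty$. So $u\in\cE^1$. The Ricci curvature is bounded, and Proposition~\ref{prop:crit} shows that $u$ is a minimizer.

\smallskip\noindent\textbf{The sequence.}
For $0<\delta<\frac14$ put $T=\delta^{-11/2}$. Let $f$ be a smooth convex function on $[0,1]$ which vanishes on $[0,\delta]$, with $f''$ supported in $[\delta,2\delta]$ and $\int f''=T$. For $\lambda\in[0,1]$, the symplectic potential $g+\lambda f$ defines a potential $u_{\delta,\lambda}\in\cE^1$. It is smooth on $X^\circ$ and equals $u$ near $D$, and its variation in $\lambda$ is $-f(x)$. Put $P_\lambda=p/(g''+\lambda f'')$, so that $P-P_\lambda$ is supported in $[\delta,2\delta]$. The first variation formula gives
\[
\frac d{d\lambda}M(u_{\delta,\lambda})=c_0\int_0^1f\,(P-P_\lambda)''\,dx=c_0\int_0^1f''(P-P_\lambda)\,dx\le CT\delta^6=C\delta^{1/2}.
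\]
So $M(u_{\delta,1})\to M(u)=\inf M$ as $\delta\to0$.

Up to constants, the $G$-orbit of $u_{\delta,1}$ is given by the symplectic potentials $g_a=g+\tilde f+ax$, with $a\in\mathbb R$. Here $\tilde f(x)=\int_x^1(x'-x)f''(x')\,dx'$ vanishes on $[2\delta,1]$, and $\tilde f\ge T(\delta-x)$ on $[0,\delta]$. The Legendre transform of $\psi_0$ is bounded. So, by Legendre duality, the potential $v_a$ associated with $g_a$ satisfies
\[
\sup v_a=-\inf g_a+O(1),\qquad E(v_a)=-c_0\int g_a\,p\,dx+O(1).
\]
Therefore
\[
J(v_a)\ge c_0\int_0^1(g_a-\inf g_a)\,p\,dx-C .
\]
The function $g$ is bounded below, and it is bounded on $[\frac12,1]$. The part of the integral over $[\frac12,1]$ is thus at least $c|a|-C$. On $(0,\delta)$ we have $g_a-\inf g_a\ge g_a-g_a(\frac12)\ge T(\delta-x)-|a|-C$, so the part over $(0,\delta)$ is at least $cT\delta^5-|a|-C$. The integrand is nonnegative, and together these bounds give
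\[
J_G(u_{\delta,1})\ge c'T\delta^5-C=c'\delta^{-1/2}-C\longrightarrow\infty .
\]
This proves Theorem~\ref{thm:ex}.\qed

\end{document}
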